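# Transfer of energy for gravity water waves with any constant vorticity and any depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rest state of the two-dimensional periodic gravity water wave system is unstable in high Sobolev norms, for every constant vorticity (including zero) and every depth. Data of size $\delta$ in an arbitrarily strong Sobolev norm reach size $\delta^{-M}$ in a fixed norm, while a prescribed weaker norm stays below $\delta$. For irrotational waves in deep water this happens within time $C\delta^{-3}|\log\delta|$. Hence the stability time $\delta^{-3}$ of Berti, Feola and Pusateri is optimal up to a logarithm.

## 1. Introduction

A perfect fluid with constant vorticity $\gamma\in\mathbb R$ fills the region $\{x\in\mathbb T,\ -h<y<\eta(t,x)\}$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $h\in(0,\infty]$. We rescale time so that gravity equals $1$. The velocity is $(-\gamma y,0)+\nabla\Phi$, where $\Phi$ is harmonic and $\Phi_y=0$ at the bottom.

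Let $\psi$ and $(V,B)$ be the traces of $\Phi$ and $\nabla\Phi$ on the surface. Then $\psi_x=V+B\eta_x$, and the Dirichlet–Neumann operator is $G(\eta)\psi=B-V\eta_x$. The pair $u=(\eta,\psi)$ solves

$$
\begin{aligned}
\eta_t&=G(\eta)\psi+\gamma\eta\eta_x,\\
\psi_t&=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}+\gamma\eta\psi_x+\gamma\partial_x^{-1}G(\eta)\psi .
\end{aligned}\tag{1.1}
$$

Both unknowns have zero mean, and the second equation holds modulo constants. We write $\|\cdot\|_s$ for the $H^s(\mathbb T)$ norm, $\langle f,g\rangle=\frac1{2\pi}\int f\bar g$, and

$$\|u\|_{X^s}=\|\eta\|_{s+1/2}+\|\psi\|_{s+1/2}+\|V\|_s+\|B\|_s .$$

### Previous results

Langella, Maspero, Murgante and Terracina [LMMT] proved the following for $h=\infty$ and $\gamma^2\in\mathbb Q\setminus\{0\}$. There is $s_0$ such that, for all $s>5s_0$ and $0<\delta<1<K$, some solution with $\|u(0)\|_{X^s}\le\delta$ has the following behaviour. Each of $\|\eta\|_{s+1/2}$, $\|V\|_s$, $\|B\|_s$ reaches $K$ at some time, while $\|u\|_{X^{s_0}}\le2\delta$ throughout.

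To our knowledge this is the only previous result of this kind for (1.1). It uses a two-wave resonance that requires the arithmetic condition on $\gamma$. The results on small scale creation in [HLY, T] concern the gradient of a non-constant vorticity, in the presence of surface tension.

In the opposite direction, deep water solutions of size $\delta$ remain small for a time $c\delta^{-2}$, for every $\gamma$ [IT]. For $\gamma=0$, $h=\infty$ and large $S$, Berti, Feola and Pusateri [BFP, Theorem 1.2] proved that $\|u(0)\|_{X^S}\le\delta$ implies $\|u(t)\|_S\le C\delta$ for $|t|\le c\delta^{-3}$. They expected this time to be optimal.

### Main result

**Theorem 1.** *Let $\gamma\in\mathbb R$ and $h\in(0,\infty]$. Put $r=3$ if $\gamma=0$ and $r=4$ if $\gamma\ne0$. There is $s_0$ with the following property. Given $s\ge s_0$, $0\le s'<s\le S$ and $M\ge1$, there are $C,\delta_0>0$ such that, for every $\delta\in(0,\delta_0)$, system (1.1) has a solution on an interval $[0,T]$, continuous in $X^S$, with*

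$$\|u(0)\|_{X^S}\le\delta,\qquad \sup_{[0,T]}\|u\|_{X^{s'}}\le\delta,$$

$$\min\big\{\|\eta(T)\|_{s+1/2},\ \|V(T)\|_s,\ \|B(T)\|_s\big\}\ge\delta^{-M}.$$

*Moreover $T\le C\delta^{-r}|\log\delta|$ if $h=\infty$, and $T\le\delta^{-r}|\log\delta|^C$ if $h<\infty$.*

This contains the main theorem of [LMMT] and goes beyond it in four ways.

1. There is no condition on the vorticity or the depth. In particular the classical irrotational problem is covered.
2. The data are small in an arbitrarily strong norm $X^S$, independent of the norm $X^s$ that grows.
3. Any prescribed norm below $X^s$ stays small, and the three components are large at the same time.
4. The stability time of [BFP] is optimal up to one logarithm.

As in [LMMT], the threshold $s_0$ is not computed, and the statement concerns finite time intervals.

### Method

From [MM, LMMT] we take the idea that a resonant transport field which changes sign drives energy to high frequencies, and that a positive commutator detects this. A related principle for the Euler equations is used in [AS].

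We obtain such a field from resonances of higher order that need no condition on $\gamma$. For $\gamma=0$ we use three waves with frequencies $1$, $p$ and $p+1$. For $\gamma\ne0$ we use four waves and the identity $\Omega_j-\Omega_{-j}=\gamma$ between the linear frequencies. The resulting drift of the surface particles is computed in Lagrangian variables.

We do not put the nonlinear equation in normal form. Instead, as in Grenier's instability method [G], we compare the solution with a very accurate approximate solution. Finite depth is reduced to infinite depth by scaling.

## 2. Preliminaries

### 2.1. The Dirichlet–Neumann operator and linearization

Let $D=-\mathrm i\partial_x$, let $T_f$ denote the paraproduct, and let $w=\psi-T_B\eta$ be Alinhac's good unknown. We use three standard facts.

**(D1)** For each half-integer $\rho\ge7/2$, the map $\eta\mapsto G(\eta)\in\mathcal L(H^\rho,H^{\rho-1})$ is analytic near $0\in H^\rho$. The operator $G(\eta)$ is symmetric, and $dG(\eta)[\dot\eta]\psi=-G(\eta)(B\dot\eta)-(V\dot\eta)_x$. See [L] and [BMV].

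**(D2)** For a smooth family of small smooth profiles $\eta$, the operator $G(\eta)-|D|$ has a smooth kernel, which depends smoothly on the parameters [BM]. We use this only for $h=\infty$.

**(D3)** There is $\sigma$ such that, for $\rho\ge\sigma$ and $\|u\|_\sigma$ small depending on $\rho$,

$$\|G(\eta)\psi-G(0)w+\partial_xT_V\eta\|_\rho\le C_\rho\|u\|_\sigma\|u\|_\rho .$$

This is a weak form of the paralinearization of [AM]. For the tame periodic version see [BD, Chapter 7], [BMM] and [LMMT, Lemma A.1].

Put

$$W=V-\gamma\eta,\qquad \mathcal D=\partial_t+W\partial_x,\qquad \mathfrak g=1+\mathcal DB .$$

Differentiating the second equation of (1.1) in $x$ gives the equivalent system

$$\mathcal D\eta=B,\qquad \mathcal DW+(1+\mathcal DB)\eta_x=0.\tag{2.1}$$

The second and third terms on the right of the equation for $\psi_t$ form a function of $(\eta_x,\psi_x,G(\eta)\psi)$ whose partial derivatives are $(BV,-V,B)$. Use this and (D1) to linearize the right side of (1.1) along any smooth curve $u(t)$. In the variables $\mathsf q=\dot\eta$ and $\phi=\dot\psi-B\dot\eta$, the linearized equation is

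$$\mathsf q_t=G(\eta)\phi-(W\mathsf q)_x,\qquad \phi_t=-W\phi_x-\mathfrak g\mathsf q+\gamma\partial_x^{-1}G(\eta)\phi .\tag{2.2}$$

With Wahlén's variable $\mathsf p=\phi-\frac\gamma2\partial_x^{-1}\mathsf q$ (see [W]), this is the canonical Hamiltonian system on zero-mean functions with Hamiltonian

$$\tfrac12\langle G(\eta)\phi,\phi\rangle+\tfrac12\langle\mathfrak g\mathsf q,\mathsf q\rangle+\langle W\mathsf q,\mathsf p_x\rangle .\tag{2.3}$$

### 2.2. Local theory

Let $E_s=(\|\eta\|_{s+1/2}^2+\|w\|_{s+1}^2)^{1/2}$. The next lemma is the usual energy method (compare [ABZ, IT]). We recall why it holds for all $\gamma$ and $h$.

**Lemma 2.** *Fix $\gamma$ and $h$. There is a half-integer $\sigma\ge7/2$ such that, for each $s\ge\sigma+2$, there are $\delta_s,C_s>0$ with the following properties.*

*(a) If a solution has $E_{s+2}$ bounded and $\|u\|_\sigma\le\delta_s$ on an interval, then on that interval*

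$$\|(\partial_t+T_W\partial_x)\eta-|D|w\|_{s+1/2}+\|(\partial_t+T_W\partial_x)w+T_{\mathfrak g}\eta\|_{s+1}\le C_sE_s,\tag{2.4}$$

$$\|V-w_x\|_s+\|B-G(0)w\|_s\le C_s\|u\|_\sigma E_s,\tag{2.5}$$

$$E_s(t)\le C_se^{C_s|t-t'|}E_s(t').\tag{2.6}$$

*In particular $E_s$ is equivalent to $\|u\|_{X^s}$.*

*(b) A smooth datum with $\|u(0)\|_\sigma<\delta_s/2$ generates a solution with $E_s$ locally bounded, which can be continued as long as $\|u\|_\sigma\le\delta_s/2$. It has every spatial period that the datum has.*

*Proof.* Take $\sigma$ large. The bound on the first term of (2.4) follows from (D3). Modulo terms bounded in $H^{s+1}$ by $C_sE_s$, Bony's paralinearization formula and (D3) give

$$
\begin{aligned}
\psi_t&\equiv-\eta-T_W\psi_x+T_BG(\eta)\psi+T_{BV}\eta_x+\gamma T_{B\eta_x}\eta,\\
T_B\eta_t&\equiv T_BG(\eta)\psi+\gamma T_{B\eta}\eta_x+\gamma T_{B\eta_x}\eta .
\end{aligned}
$$

Subtracting and inserting $\psi=w+T_B\eta$ gives $w_t\equiv-T_Ww_x-T_{\mathfrak g}\eta$. This proves (2.4).

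For (2.5), paralinearize $V=\psi_x-B\eta_x$ and $B=G(\eta)\psi+V\eta_x$. The terms $T_B\eta_x$ and $T_V\eta_x$ cancel. The remaining errors are at most $C_s\|u\|_\sigma(E_s+\|V\|_s+\|B\|_s)$, and the last two terms are absorbed.

For (2.6), differentiate $\|T_{\sqrt{\mathfrak g}}|D|^{s+1/2}\eta\|_0^2+\|w\|_{s+1}^2$. By (2.4) and symbolic calculus, its derivative is bounded by $C_sE_s^2$.

For (b), add $\varsigma u_{xx}$ to (1.1), with $0<\varsigma\le1$. This gives a semilinear parabolic problem. The equation for $w$ acquires the term $\varsigma(w_{xx}+2T_{B_x}\eta_x+T_{B_{xx}}\eta)$. The new terms contribute at most $\varsigma(-cE_{s+1}^2+C_sE_{s+1}E_{s+1/2})$ to the derivative of the energy. By interpolation this is at most a constant times $E_s^2$. Hence (2.6) holds forward in time, uniformly in $\varsigma$, and (b) follows by compactness and continuation. ∎

### 2.3. Reduction to infinite depth

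In this subsection a subscript on $G$ indicates the depth.

**Lemma 3.** *For $\|u\|_\sigma$ small and $h$ large, $\|G_h(\eta)\psi-G_\infty(\eta)\psi\|_{\sigma-1}\le Ce^{-h}$, with $C$ independent of $h$.*

*Proof.* Let $\Phi$ be the deep water potential with trace $f$, and put $\Phi'(x,y)=\Phi(x,-2h-y)$. Then $\Phi+\Phi'$ is harmonic and satisfies the Neumann condition at $y=-h$. Hence

$$G_h(\eta)(1+R_1)=G_\infty(\eta)+R_2,$$

where $R_1f$ and $R_2f$ are the surface traces of $\Phi'$ (modulo constants) and of $\Phi'_y-\eta_x\Phi'_x$.

Expanding $\Phi$ in a Fourier series on $\{y\le-1\}$ shows that every derivative of $\Phi'$ is at most $Ce^{-2h}\|f\|_\sigma$ on $\{|y|\le1\}$. So $R_1:H^\sigma\to H^\sigma$ and $R_2:H^\sigma\to H^{\sigma-1}$ have norm at most $Ce^{-2h}$. Inverting $1+R_1$ gives the claim. ∎

For a positive integer $n$, the map

$$(\eta,\psi)\longmapsto(n^{-1}\eta,\ n^{-3/2}\psi)(\sqrt n\,t,\,nx)\tag{2.7}$$

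sends solutions with parameters $(\gamma/\sqrt n,\ nh)$ to solutions with parameters $(\gamma,h)$.

**Conventions.** From now on $N\ge10$ is a fixed integer and $\varepsilon>0$ tends to zero. If $h=\infty$, then $n$ is a large fixed integer, depending on $N$ and $\gamma$. If $h<\infty$, then

$$n=\lceil(N+1)h^{-1}|\log\varepsilon|\rceil,\qquad\text{so that}\quad e^{-nh}\le\varepsilon^{N+1}.$$

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le Cn^CY$ with $C$ independent of $\varepsilon$. For functions and operators this refers to any fixed Sobolev norm or symbol seminorm, unless one is specified. Note that $n^C\varepsilon^\theta\to0$ for every $\theta>0$.

In Sections 3–5, the letter $\gamma$ denotes the rescaled vorticity, and $u_t=\mathcal X(u)$ denotes (1.1) with that vorticity and infinite depth. Thus either $\gamma=0$, or $\gamma$ is small and nonzero with $|\gamma|^{-1}\lesssim1$.

## 3. The background wave

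### 3.1. Choice of modes

A linear wave $e^{\mathrm i(jx-\varpi t)}$ with $j\ne0$ has frequency $\varpi=\Omega_j$ or $\varpi=-\Omega_{-j}$, where

$$\Omega_j=\sqrt{|j|+\gamma^2/4}+\tfrac\gamma2\operatorname{sgn}j .$$

We choose $r$ wave numbers $\mathbf k=(k_1,\dots,k_r)$ and a vector $\ell_*\in\{\pm1\}^r$ as follows.

- If $\gamma=0$, let $\mathbf k=(1,p^2,(p+1)^2)$ and $\ell_*=(-1,-1,1)$. Here $p=m^2+1$, and $m$ is an odd integer, large depending on $N$.
- If $\gamma\ne0$, let $\mathbf k=(6,-6,-2,2)$ and $\ell_*=(1,-1,1,-1)$.

Put $\mathbf\Omega=(\Omega_{k_1},\dots,\Omega_{k_r})$ and $\mathcal K=\{k_1,\dots,k_r\}$. In both cases

$$\ell_*\cdot\mathbf\Omega=0,\qquad \kappa:=\ell_*\cdot\mathbf k>0 .$$

For $\ell\in\mathbb Z^r$ write $|\ell|=\sum|\ell_i|$, and let $e_1,\dots,e_r$ be the standard basis. Inequalities between vectors refer to the componentwise partial order.

**Lemma 4.**

*(i) If $|\ell|\le r$, then $\ell\cdot\mathbf\Omega=0$ only if $\ell\in\{0,\pm\ell_*\}$.*

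*(ii) If $|\ell|\le N$ and $j=\ell\cdot\mathbf k\ne0$, then $\ell\cdot\mathbf\Omega=\Omega_j$ only if $\ell\in\{e_1,\dots,e_r\}$.*

*(iii) If $|\ell|\le r$, $j,j'\notin\mathcal K\cup\{0\}$ and $j+j'=\ell\cdot\mathbf k$, then $\ell\cdot\mathbf\Omega=\Omega_j+\Omega_{j'}$ only if $\gamma=0$, $\ell\ge0$, $|\ell|\ge2$ and $jj'<0$.*

*Whenever one of these three frequency relations fails, its two sides differ by $\gtrsim1$.*

*Proof for $\gamma\ne0$.* The functions $\gamma$ and $\sqrt{j+\gamma^2/4}$, $j\ge1$, are linearly independent, because the square roots have distinct branch points. So a finite sum $\sum c_j\Omega_j$ vanishes identically in $\gamma$ if and only if $c_j+c_{-j}=0$ for all $j$ and $\sum_{j>0}c_j=0$.

An identity in (i) therefore forces $\ell\in\mathbb Z\ell_*$. Since $\mathcal K=-\mathcal K$, an identity in (iii) is impossible. An identity in (ii) forces $j=k_i$ for some $i$ and $\ell-e_i\in\mathbb Z\ell_*$. Then $\ell=e_i$, because $(\ell-e_i)\cdot\mathbf k=0$ and $\kappa\ne0$.

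In (iii) the difference of the two sides is large for large $|j|$. Only finitely many nonzero analytic functions of $\gamma$ remain. Each has modulus at least $c|\gamma|^C$ for small $\gamma$.

*Proof for $\gamma=0$.* Here $\mathbf\Omega=(p_1,p_2,p_3)=(1,p,p+1)$. With $\xi=\ell_1+\ell_3$ and $\upsilon=\ell_2+\ell_3$,

$$L:=\ell\cdot\mathbf\Omega=\xi+\upsilon p,\qquad K:=\ell\cdot\mathbf k=\xi+2\ell_3p+\upsilon p^2 .$$

For large $p$, the relation $L=0$ forces $\xi=\upsilon=0$, which gives (i). In (ii), the relation $L^2=\pm K$ must hold as a polynomial identity in $p$. After replacing $\ell$ by $\pm\ell$, this says that $\xi,\upsilon\in\{0,1\}$ and $\ell_3=\xi\upsilon$. Hence $\ell=\pm e_i$, and the sign is $+$ because $L>0$.

In (iii), the numbers $x=\sqrt{|j|}$ and $y=\sqrt{|j'|}$ have integer sum $L$, so they are positive integers.

- If $jj'>0$, then $L^2-|K|=2xy$ and $2|K|-L^2=(x-y)^2$.
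- If $jj'<0$, then $L^2-|K|=2L\min(x,y)$.

In both cases

$$L^2-K\ge2L-2\ge2.\tag{3.1}$$

If the positive entries of $\ell$ sum to at most $1$, then $L>0$ implies $K\ge L^2$, contradicting (3.1).

Suppose next that $\ell=e_a+e_b-e_c$ with $c\notin\{a,b\}$. Then $L^2-K=2(p_a-p_c)(p_b-p_c)$. If $p_c\ne1$, then $L\le0$, or $L^2-K<0$, or $L^2-K=2$ with $L\ge p-1$. Each possibility contradicts (3.1). If $p_c=1$, then $K>0$ and

$$\big(L,\tfrac12(L^2-K)\big)\in\big\{(2p-1,(p-1)^2),\ (2p,p(p-1)),\ (2p+1,p^2)\big\}.$$

Since $p$ is even, the first entry never divides the second, which excludes $jj'<0$. Also $2K-L^2\in\{4p-3,\,4p,\,4p+1\}$ lies strictly between $(2m)^2$ and $(2m+1)^2$, which excludes $jj'>0$.

There remains the case $\ell\ge0$, $|\ell|\ge2$. Suppose that $jj'>0$. If $|\ell|=2$, then $\{x,y\}=\{p_a,p_b\}$, so $j\in\mathcal K$, which is excluded. If $|\ell|=3$, then $2K-L^2<0$ unless the three frequencies are $1,1,q$ with $q\in\{p,p+1\}$. In that case $2K-L^2=(q-2)^2-4$ is not a square. This proves (iii). The lower bound again reduces to finitely many cases. ∎

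### 3.2. Approximate solutions

For $a\in\mathbb C^r$ put $I_i=|a_i|^2$. The monomial $a^{\mathsf m}\bar a^{\mathsf m'}$ has *index* $\ell=\mathsf m-\mathsf m'$.

A family of functions or operators depending on $a$ is *covariant* if replacing each $a_i$ by $e^{\mathrm ik_i\xi}a_i$ has the same effect as translating $x$ by $\xi$. Its Taylor coefficients of index $\ell$ then have wave number $\ell\cdot\mathbf k$, or, for operators, shift wave numbers by $\ell\cdot\mathbf k$. We always assume $|a|\lesssim\varepsilon$.

**Lemma 5.** *There are a real covariant polynomial $\mathbf U(a)$, with $\mathbf U(0)=0$ and first component*

$$\sum_i\big(a_ie^{\mathrm ik_ix}+\bar a_ie^{-\mathrm ik_ix}\big)+O(|a|^2),$$

*and a real polynomial $\omega(I)=\mathbf\Omega+O(|I|)$, both with coefficients $O(1)$, with the following property. If $a_i(t)=e^{-\mathrm i\omega_i(I)t}a_i$ and $u_a(t)=\mathbf U(a(t))$, then*

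$$\partial_tu_a-\mathcal X(u_a)=\mathcal R(a(t)),\qquad \mathcal R(a)=O(|a|^{N+1}),\quad d\mathcal R(a)=O(|a|^N).$$

*Proof.* This is a truncated Lindstedt series. Its linear part is the superposition of the linear waves $(k_i,\Omega_{k_i})$. Consider the monomials of degrees $2,\dots,N$ in increasing order of degree. The coefficient $U$ of a monomial of index $\ell$ must solve

$$\big(-\mathrm i\,\ell\cdot\mathbf\Omega-d\mathcal X(0)\big)U=\text{known terms}$$

at wave number $j=\ell\cdot\mathbf k$. If $j=0$ there is nothing to solve, because we work with zero-mean functions. Otherwise $d\mathcal X(0)$ acts as a $2\times2$ matrix with the distinct eigenvalues $-\mathrm i\Omega_j$ and $\mathrm i\Omega_{-j}$. By Lemma 4(ii), applied to $\pm\ell$, the equation has a unique solution unless $\ell=\pm e_i$.

If $\ell=e_i$, the monomial is $a_iI^{\mathsf m}$. The coefficient of $I^{\mathsf m}$ in $\omega_i$ then adds to the equation a free multiple of the eigenvector for $-\mathrm i\Omega_{k_i}$. We use it to cancel that component and solve in the other eigenspace. The case $\ell=-e_i$ is the complex conjugate.

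It remains to check that $\omega$ is real. Call $(\eta_j,\psi_j)e^{\mathrm ijx}$ symmetric if $\eta_j$ is real and $\psi_j$ is imaginary. Both eigenvectors can be chosen symmetric. System (1.1) is invariant under $(\eta,\psi)(t,x)\mapsto(\eta,-\psi)(-t,-x)$. So, by induction, the known terms are $\mathrm i$ times symmetric vectors, the coefficients of $\mathbf U$ are symmetric, and those of $\omega$ are real.

The bounds follow from Lemma 4 and (D1). ∎

## 4. The drift of the surface particles

In Sections 4 and 5, the functions $\eta,V,B,W,\mathfrak g$ are those of $u_a$. Put $b_i=a_i$ if $\ell_{*i}=1$, and $b_i=\bar a_i$ if $\ell_{*i}=-1$.

**Lemma 6.** *There is a real covariant polynomial $\beta=O(|a|)$ such that, in the coordinate $\alpha$ defined by $x=\mathsf x(t,\alpha):=\alpha+\beta(a(t))(\alpha)$, one has $\mathcal D=\partial_t+\widetilde W\partial_\alpha$ with*

$$\widetilde W=c(I)+2\operatorname{Re}\big(\Gamma\,b_1(t)\cdots b_r(t)\,e^{\mathrm i\kappa\alpha}\big)+O(|a|^{r+1}).\tag{4.1}$$

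*Here $c$ is a real polynomial with $c(0)=0$, and $\Gamma$ is a constant. All coefficients are $O(1)$.*

*Proof.* The function $\widetilde W$ is defined by $\beta_t+\widetilde W(1+\beta_\alpha)=W(t,\alpha+\beta)$. At a monomial of degree at most $r$ and index $\ell$, this equation determines

$$-\mathrm i(\ell\cdot\mathbf\Omega)(\text{coefficient of }\beta)+(\text{coefficient of }\widetilde W)$$

from $W$ and the terms of lower degree. If $\ell\cdot\mathbf\Omega\ne0$, choose the coefficient of $\beta$ so that the coefficient of $\widetilde W$ vanishes. Otherwise take the coefficient of $\beta$ to be zero. Lemma 4(i) gives (4.1). ∎

The next lemma is the main computation.

**Lemma 7.** *One has $|\Gamma|\gtrsim1$.*

*Proof.* **Step 1: a recursion.** Put $\mathsf y=\eta(t,\mathsf x)$ and $F=(V-\mathrm iB)(t,\mathsf x)$. By (2.1), up to $O(|a|^{N+1})$,

$$F=\mathcal D\mathsf x-\mathrm i\mathcal D\mathsf y+\gamma\mathsf y,\qquad \mathsf x_\alpha\mathcal D^2\mathsf x+\mathsf y_\alpha(1+\mathcal D^2\mathsf y)=0.\tag{4.2}$$

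The function $F$ is the trace of $\Phi_x-\mathrm i\Phi_y$, which is holomorphic and decays as $y\to-\infty$. Cauchy's theorem gives

$$\int_{\mathbb T}F_\alpha\,e^{-\mathrm ij(\mathsf x+\mathrm i\mathsf y)}\,d\alpha=0\qquad(j\ge1).\tag{4.3}$$

For a nonempty set $J\subset\{1,\dots,r\}$ put

$$b_J=\prod_{i\in J}b_i,\qquad \kappa_J=\sum_{i\in J}\ell_{*i}k_i,\qquad \varpi_J=\sum_{i\in J}\ell_{*i}\Omega_{k_i}.$$

Let $\mathrm iX_J$, $Y_J$, $F_J$ be the coefficients of $b_Je^{\mathrm i\kappa_J\alpha}$ in $\beta$, $\mathsf y$, $F$, and let $P_J=X_J+Y_J$. Write $[e^{jP}]_J$ for the coefficient of $b_J$ in $\exp(j\sum_{J'}P_{J'}b_{J'})$.

Terms containing a factor $I_i$ do not affect these coefficients. So $\mathcal D$ acts on them as multiplication by $-\mathrm i\varpi_J$. The only exception is that $\mathcal D\alpha=\widetilde W$ contributes $\Gamma$ when $J$ is the full set.

In the next two formulas the sums run over ordered splittings $J=J'\sqcup J''$ into nonempty sets. Define

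$$\mathcal N_J=\sum\varpi_{J'}^2\,\kappa_{J''}\,(X_{J'}X_{J''}-Y_{J'}Y_{J''}).$$

If $\kappa_J>0$, then (4.3) with $j=\kappa_J$ gives

$$F_J=-\frac1{\kappa_J}\sum\kappa_{J'}F_{J'}\,[e^{\kappa_JP}]_{J''}.\tag{4.4}$$

For a proper subset $J$, equations (4.2) give $\kappa_JY_J-\varpi_J^2X_J+\mathcal N_J=0$ and the first identity below. The second identity follows by eliminating $X_J$:

$$F_J=\varpi_J(X_J-Y_J)+\gamma Y_J,\qquad \Delta_JY_J=\varpi_JF_J-\mathcal N_J,\tag{4.5}$$

where $\Delta_J=\kappa_J-\varpi_J^2+\gamma\varpi_J$. For the full set $J$ we have $\varpi_J=0$, and (4.2) gives

$$\kappa Y_J=-\mathcal N_J,\qquad \Gamma=F_J-\gamma Y_J.\tag{4.6}$$

The recursion starts from $Y_i=1$ and $X_i=\kappa_i/\varpi_i^2$. If $\kappa_i>0$, then $F_i=0$.

Exactly one set with at least two elements has $\kappa_J\le0$. It is $\{1,2\}$ if $\gamma=0$, and $\{3,4\}$ if $\gamma\ne0$. For this pair $\{i,i'\}$ one has $X_iX_{i'}=1$. Apply the same recursion to the conjugate monomial $\bar b_J$, whose two waves have positive wave numbers. It gives $F=\mathcal N=0$, hence $X=Y=0$ by Lemma 4. Since $\beta$ and $\mathsf y$ are real, $X_J=Y_J=F_J=0$ for this pair.

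**Step 2: $\gamma=0$.** With $(p_1,p_2,p_3)=(1,p,p+1)$ we have

$$P_1=P_2=0,\qquad P_3=2,\qquad F_1=2p_1,\qquad F_2=2p_2,\qquad F_3=0 .$$

For $J=\{1,3\}$ we get $\varpi_{13}=p_2$, $\Delta_{13}=2p_1p_2$, $\mathcal N_{13}=0$ and $F_{13}=4p_1^3$. Hence $Y_{13}=2p_1^2$ and $P_{13}=4p_1^2p_3/p_2$. In the same way, $P_{23}=4p_2^2p_3/p_1$. Therefore

$$\Gamma=p_1^2F_1P_{23}+p_2^2F_2P_{13}=16\,p_1^2p_2^2p_3\ne0 .$$

**Step 3: $\gamma\ne0$.** The recursion expresses $\Gamma$ as a rational function of $\gamma$, $\Omega_{\pm2}$ and $\Omega_{\pm6}$. So $\Gamma$ extends meromorphically in $\gamma$ to a strip around the real axis. It suffices to show that this extension is not identically zero, for then $|\Gamma|\ge c|\gamma|^C$ for small $\gamma\ne0$. We show that it has a pole at $\gamma=1$.

At $\gamma=1$, formulas (4.4) and (4.5) give the following values.

| $J$ | $\kappa_J$ | $\varpi_J$ | $F_J$ | $\mathcal N_J$ | $Y_J$ | $X_J$ | $P_J$ |
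|---|---|---|---|---|---|---|---|
| $1$ | $6$ | $3$ | $0$ | $0$ | $1$ | $2/3$ | $5/3$ |
| $2$ | $6$ | $-2$ | $0$ | $0$ | $1$ | $3/2$ | $5/2$ |
| $3$ | $-2$ | $1$ | $-2$ | $0$ | $1$ | $-2$ | $-1$ |
| $4$ | $-2$ | $-2$ | $4$ | $0$ | $1$ | $-1/2$ | $1/2$ |
| $13$ | $4$ | $4$ | $-20/3$ | $28$ | $41/6$ | $83/24$ | $247/24$ |
| $14$ | $4$ | $1$ | $40/3$ | $-8$ | $16/3$ | $40/3$ | $56/3$ |

For $J=12,13,14,23,24,123,124,234$, the pairs $(\varpi_J,\Delta_J)$ are

$$(1,12),\ (4,-8),\ (1,4),\ (-1,2),\ (-4,-16),\ (2,8),\ (-1,8),\ (-3,-10).$$

No entry vanishes, so all coefficients for these sets are regular at $\gamma=1$.

For $J=134$ we have $\kappa_J=\varpi_J=2$ and $\Delta_J=0$, while

$$
\begin{aligned}
F_{134}&=2F_3(P_{14}+2P_1P_4)+2F_4(P_{13}+2P_1P_3)-4F_{13}P_4-4F_{14}P_3\\
&=\tfrac13(-244+167+40+160)=41,\\
\mathcal N_{134}&=-16(X_{13}X_4-Y_{13})+2(X_{14}X_3-Y_{14})=137-64=73 .
\end{aligned}
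$$

Thus $\Delta_{134}Y_{134}\to2\cdot41-73=9$ as $\gamma\to1$. Hence $Y_{134}$ has a pole, and $X_{134}/Y_{134}\to\frac12$ by (4.5).

In formula (4.4) for $F_{1234}$, the singular quantity $P_{134}$ occurs only multiplied by $F_2$, which vanishes identically. So $F_{1234}$ is regular. The singular part of $\mathcal N_{1234}$ is

$$8\varpi_2^2\,(X_2X_{134}-Y_{134})=(-8+o(1))\,Y_{134}.$$

Since $\kappa=8$, formula (4.6) gives $\Gamma/Y_{134}\to-1$. So $\Gamma$ has a pole at $\gamma=1$. ∎

Next we choose the amplitudes so that the resonant pattern in (4.1) travels with the mean drift $c$.

**Lemma 8.** *For small $\varepsilon$ there is $a$, with $C^{-1}\varepsilon\le|a_i|\le C\varepsilon$ for all $i$, such that $\ell_*\cdot\omega(I)=\kappa\,c(I)$.*

*Proof.* Put $\mathsf d(I)=\ell_*\cdot\omega(I)-\kappa c(I)$, so that $\mathsf d(0)=0$. The linear part of $\mathsf d$ is continuous in $\gamma$ at $0$. Indeed, its computation involves only the terms of $\mathbf U$ of degree at most two and the linear terms of $\beta$. The corresponding divisors do not vanish at $\gamma=0$, by strict subadditivity of the square root.

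At $\gamma=0$ the linear parts of $c$ and $\omega$ are classical. The first is the Stokes drift, the mean of the quadratic part of $\beta V_x-B\eta_x$:

$$c=\sum_ic_i+O(|I|^2),\qquad c_i=4k_i\sqrt{|k_i|}\,I_i .$$

The second is given by the Birkhoff normal form of degree four ([DZ]; see [BFP, Theorem 1.1]), which is

$$\sum_j\sqrt{|j|}\,|z_j|^2+\frac1{4\pi}\sum_j|j|^3|z_j|^4+\frac1{2\pi}\sum_{j\ne j'}jj'\min(|j|,|j'|)\,|z_j|^2|z_{j'}|^2 .$$

Here $|z_{k_i}|^2=4\pi I_i/\sqrt{|k_i|}$ to leading order. Differentiating with respect to $|z_{k_i}|^2$ gives

$$\omega_i=\sqrt{|k_i|}+k_i\Big(\tfrac12c_i+\sum_{l\ne i}\min\big(1,|k_i/k_l|\big)\,c_l\Big)+O(|I|^2).$$

So at $\gamma=0$ the linear part of $\mathsf d$ is

$$-\sum_i\ell_{*i}k_i\Big(\tfrac12c_i+\sum_{|k_l|>|k_i|}\big(1-|k_i/k_l|\big)c_l\Big).$$

For $\mathbf k=(1,p^2,(p+1)^2)$, the coefficient of $c_1$ is $\frac12$. With $x_i=k_i/k_3$, the coefficient of $c_3$ is $-k_3\big(\frac12-x_1(1-x_1)-x_2(1-x_2)\big)<0$.

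For $\mathbf k=(6,-6,-2,2)$, the coefficients of $c_3$ and $c_4$ both equal $1$, and $c_3/I_3<0<c_4/I_4$.

In both cases there are fixed $I^\pm\in(0,\infty)^r$ with $\pm\mathsf d(\varepsilon^2I^\pm)>0$ for small $\gamma$ and $\varepsilon$. The intermediate value theorem on the segment between $\varepsilon^2I^-$ and $\varepsilon^2I^+$ gives the claim. ∎

We fix this $a$ from now on.

**Lemma 9.** *There are $\nu\gtrsim\varepsilon^r$, $\vartheta_0\in\mathbb R$ and a smooth real function $\chi(t,x)=O(1)$ such that, for all $t$ and $x$,*

$$|\chi|\le2,\qquad \chi_t+W\chi_x-W_x\chi\ge\nu,\qquad \chi(0,x)=\cos(\kappa x+\vartheta_0)+O(\varepsilon).$$

*Proof.* By Lemmas 6–8,

$$\widetilde W=c-\varrho\sin\vartheta+O(\varepsilon^{r+1}),\qquad \vartheta=\kappa(\alpha-ct)+\vartheta_0,\qquad \varrho=2|\Gamma a_1\cdots a_r|\gtrsim\varepsilon^r .$$

Define $\chi$ by $\chi\,\partial_x=\cos\vartheta\,\partial_\alpha$, that is, $\chi(t,\mathsf x)=\mathsf x_\alpha\cos\vartheta$. Computing the bracket $[\mathcal D,\chi\partial_x]$ in both coordinates gives

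$$\chi_t+W\chi_x-W_x\chi=\mathsf x_\alpha\big(\varrho\kappa\sin^2\vartheta+\varrho\kappa\cos^2\vartheta+O(\varepsilon^{r+1})\big).$$

Take $\nu=\varrho\kappa/2$. ∎

## 5. The linearized equation

Let $\mathrm{OP}^m$ denote the covariant families of pseudodifferential operators of order $m$ on zero-mean functions that depend smoothly on $a$, with all derivatives $O(1)$. Let $\Pi$ be the projection on the Fourier modes in $\mathcal K$, and let $\Pi^\perp=1-\Pi$.

**Proposition 10.** *There is an invertible real-linear change of variables $z=\mathcal T(a(t))v$, with*

$$\|z\|_\rho\lesssim\|v\|_{\rho+1/4},\qquad \|v\|_\rho\lesssim\|z\|_{\rho+1/4}\qquad(\rho\in\mathbb R),\tag{5.1}$$

*that transforms $v_t=d\mathcal X(u_a)v$ into*

$$z_t=-\mathrm i(Az+\mathcal C\bar z),\qquad A=A^*,\quad \mathcal C=\mathcal C^{\mathsf T},\quad A-WD\in\mathrm{OP}^{1/2},\quad \mathcal C\in\mathrm{OP}^0.\tag{5.2}$$

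*Moreover $\Pi^\perp A\Pi$ and $\Pi^\perp\mathcal C$ are $O(\varepsilon^{r+1})$ in $\mathrm{OP}^0$.*

*Proof.* **Step 1: symmetrization.** Start from the canonical variables $(\mathsf q,\mathsf p)$ of (2.3). Let $\mathcal M$ be multiplication by $\mathfrak g^{1/4}$ followed by removal of the mean. It is symmetric and invertible on zero-mean functions, and $\mathcal M^{-1}$ differs from $\mathfrak g^{-1/4}$ by a smoothing operator. Put

$$\Lambda=|D|^{1/2}(|D|+\gamma^2/4)^{-1/4},\qquad z=\Lambda^{-1}\mathcal M\mathsf q+\mathrm i\Lambda\mathcal M^{-1}\mathsf p .$$

This change of variables is canonical and satisfies (5.1). By (2.2) and (D2),

$$z_t=-Wz_x-\mathrm i\sqrt{\mathfrak g}\,|D|^{1/2}z+\mathrm{OP}^0z+\mathrm{OP}^0\bar z .$$

The equation is Hamiltonian, so it has the form (5.2). At $a=0$ it is $z_t=-\mathrm i\Omega(D)z$.

**Step 2: removal of couplings.** Write the equation as $Z_t=\mathcal L(a(t))Z$ with $Z=(z,\bar z)$. The vectors $\mathsf e_j^+=(e^{\mathrm ijx},0)$ and $\mathsf e_j^-=(0,e^{\mathrm ijx})$ are eigenvectors of $\mathcal L(0)$. Their eigenvalues are $-\mathrm i\varpi$, with frequencies $\varpi=\Omega_j$ and $\varpi=-\Omega_{-j}$ respectively.

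Let $\mathcal E^\pm$ be the span of the $\mathsf e_j^\pm$ with $\pm j\notin\mathcal K$, and let $\mathcal E^0$ be the span of the other $2r$ vectors. We must make $\mathcal L$ block diagonal for this splitting up to $O(|a|^{r+1})$. Its off-diagonal part lies in $\mathrm{OP}^0$.

Suppose that the off-diagonal part is $O(|a|^m)$, where $1\le m\le r$. Replace $Z$ by $e^{\mathcal S(a(t))}Z$, where $\mathcal S$ is a covariant homogeneous polynomial of degree $m$. Consider a monomial of degree $m$ and index $\ell$, and the matrix entry from a basis vector of frequency $\varpi$ to one of frequency $\varpi'$. This entry of $\mathcal L$ changes by

$$-\mathrm i(\varpi+\ell\cdot\mathbf\Omega-\varpi')\tag{5.3}$$

times the same entry of $\mathcal S$. Terms of lower degree do not change.

For entries joining $\mathcal E^0$ and $\mathcal E^\pm$, the divisor (5.3) has modulus $\gtrsim1$ by Lemma 4(ii). There are finitely many such entries.

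For entries joining $\mathcal E^+$ and $\mathcal E^-$, the divisor is one of those in Lemma 4(iii). For large wave numbers it is an elliptic symbol of order $1/2$. Step 3 shows that the entry of $\mathcal L$ vanishes whenever the divisor does.

Define $\mathcal S$ by division on the off-diagonal entries with nonzero divisor, and by zero elsewhere. Then $\mathcal S\in\mathrm{OP}^{-1/2}$, and it removes all off-diagonal terms of degree $m$. The equation defining $\mathcal S$ respects the real and Hamiltonian structures, so by uniqueness $\mathcal S$ is real and Hamiltonian. Hence $e^{\mathcal S}\in\mathrm{OP}^0$ is canonical.

The first-order part of $\mathcal L$ is scalar, so $\mathcal L$ changes only by an element of $\mathrm{OP}^0$. Thus (5.1) and (5.2) persist, and $r$ steps prove the proposition.

**Step 3: the resonant entries vanish.** By Lemma 4(iii), resonant entries occur only for $\gamma=0$. By reality and the symmetry of $\mathcal C$, it suffices to treat an entry from $\mathsf e^-_{j_0}$ to $\mathsf e^+_{j_0+\ell\cdot\mathbf k}$ with $j_0>0$, $\ell\ge0$ and $|\ell|\ge2$. Since $m\le3$, the monomial is $a^\ell$ and $m=|\ell|$. We may therefore work with formal power series in $a$ and set $\bar a=0$.

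We use explicit complex solutions. They are related to the transformation of [CHSW], and for $m=2$ they recover the cancellation of [DZ]. Let

$$\zeta(t,\alpha)=\sum_{i=0}^3a_ie^{\mathrm i(j_i\alpha-\varpi_it)},\qquad \varpi_0=-\sqrt{j_0},\qquad (j_i,\varpi_i)=(k_i,\sqrt{k_i})\ \text{ for }i\ge1 .$$

Define formal series in $(t,x)$ by

$$x=\alpha+\mathrm i\zeta,\qquad \eta=\zeta,\qquad V=\mathrm i\zeta_t,\qquad \psi_x=V(1-\mathrm i\eta_x).$$

They contain only positive wave numbers. For such series the potential satisfies $\Phi_y=-\mathrm i\Phi_x$. So $V$ is indeed the trace of $\Phi_x$, and $B=-\mathrm iV=\zeta_t$. Also, $\mathcal D$ is the time derivative at fixed $\alpha$. The first equation of (2.1) therefore holds. The second, multiplied by $x_\alpha$, reads

$$\mathrm i\zeta_{tt}(1+\mathrm i\zeta_\alpha)+(1+\zeta_{tt})\zeta_\alpha=\mathrm i\zeta_{tt}+\zeta_\alpha=0 .$$

It holds because $\varpi_i^2=j_i$.

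For $a_0=0$, this solution agrees up to degree $N$ with $u_a|_{\bar a=0}$, by the uniqueness of the nonresonant coefficients in Lemma 5. Differentiate it with respect to $a_0$ at $0$, apply the changes of variables made so far, and normalize. We obtain a solution of $Z_t=\mathcal LZ$, up to degree $m$, of the form

$$Z=e^{\mathrm i\sqrt{j_0}\,t}\sum_{\ell'\ge0}a(t)^{\ell'}Z_{\ell'},\qquad Z_0=\mathsf e^-_{j_0}.$$

Here $Z_{\ell'}$ has wave number $j_0+\ell'\cdot\mathbf k$. Let $\mathcal L_{\ell'}$ be the coefficient of $a^{\ell'}$ in $\mathcal L$, and let a superscript $+$ denote the component in $\mathcal E^+$. Then

$$\mathrm i\,d_{\ell'}Z^+_{\ell'}=\sum_{0\le\ell''<\ell'}(\mathcal L_{\ell'-\ell''}Z_{\ell''})^+,\qquad d_{\ell'}=\sqrt{j_0+\ell'\cdot\mathbf k}+\sqrt{j_0}-\ell'\cdot\mathbf\Omega .$$

Resonance means $d_\ell=0$. Strict subadditivity of the square root then gives $d_{\ell'}>0$ for $\ell'<\ell$. The coefficients of $\mathcal L$ of degree less than $m$ are block diagonal, so induction gives $Z^+_{\ell'}=0$ for $\ell'<\ell$. The equation for $\ell'=\ell$ now reads $0=(\mathcal L_\ell\,\mathsf e^-_{j_0})^+$, as required. ∎

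The next proposition says that the $L^2$ norm grows at most by a fixed power of $\varepsilon^{-1}$, while an $H^{1/2}$ functional grows exponentially.

**Proposition 11.** *Let $z_t=-\mathrm i(Az+\mathcal C\bar z)+f$ on $[0,T]$, where $T\le\varepsilon^{-r-1/2}$, $z\in C([0,T];H^{3/2})$ and $f\in C([0,T];H^{1/2})$. Assume that $\|z(0)\|_0\le\mu$ and $\sup\|f\|_{1/2}\le\mu$. Put*

$$\mathcal A(t)=\big\langle\chi|D|^{1/2}z,\ |D|^{1/2}z\big\rangle .$$

*Then, for small $\varepsilon$ and all $t\in[0,T]$,*

$$\|z(t)\|_0\le\varepsilon^{-10}\mu,\qquad \mathcal A'(t)\ge\tfrac\nu4\big(\mathcal A(t)-\varepsilon^{-30}\mu^2\big).\tag{5.4}$$

*Proof.* Put $\Theta=\varepsilon^{-9/2}\ge T$ and $\mathsf z=\sup_{[0,T]}\|z\|_0$. Since $\Pi^\perp A\Pi^\perp$ is symmetric, Proposition 10 gives

$$\|\Pi^\perp z(t)\|_0\le\mu+T\big(O(\varepsilon^{r+1})\mathsf z+\mu\big)\lesssim\varepsilon^{1/2}\mathsf z+\Theta\mu .\tag{5.5}$$

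To control $\Pi z$, fix $t_1\in[0,T]$ and parametrize the family $u_a$ by $a(t_1)$. Differentiate it in a direction $e\in\mathbb C^r$ with $|e|\lesssim1$, and apply $\mathcal T(a(t))$. The derivative of $a(t)$ is $O(1+|t-t_1|)$. By Lemma 5 we obtain a function $\tilde z=O(\Theta)$ that solves (5.2) with a forcing term $\tilde f=O(\varepsilon^N\Theta)$. Moreover

$$\tilde z(t_1)=\mathcal T(0)\,d\mathbf U(0)e+O(\varepsilon).$$

The map $\mathcal T(0)d\mathbf U(0)$ is an isomorphism from $\mathbb C^r$ onto the range of $\Pi$. So we can choose $e$ such that

$$\operatorname{Im}\langle z(t_1),\tilde z(t_1)\rangle=\|\Pi z(t_1)\|_0+O(\varepsilon\mathsf z).$$

Equation (5.2) is Hamiltonian, so

$$\frac d{dt}\operatorname{Im}\langle z,\tilde z\rangle=\operatorname{Im}\big(\langle f,\tilde z\rangle+\langle z,\tilde f\rangle\big).$$

Integrating over $[0,t_1]$ gives

$$\|\Pi z(t_1)\|_0\lesssim(\varepsilon+\varepsilon^N\Theta^2)\,\mathsf z+\Theta^2\mu .$$

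We have $\Theta^2=\varepsilon^{-9}$ and $N\ge10$. Together with (5.5) this yields $\mathsf z\lesssim\varepsilon^{-9}\mu$, which proves the first inequality.

For the second, put $Q=|D|^{1/2}\chi|D|^{1/2}$. By symbolic calculus,

$$Q_t+\mathrm i[A,Q]=|D|^{1/2}(\chi_t+W\chi_x-W_x\chi)|D|^{1/2}+(\text{an operator of order }\tfrac12\text{ and size }O(1)).$$

Also $\mathcal C=\Pi\mathcal C+\Pi^\perp\mathcal C$, where the first term is smoothing and the second is $O(\varepsilon^{r+1})$ in $\mathrm{OP}^0$. Lemma 9 gives

$$
\begin{aligned}
\mathcal A'&\ge\big(\nu-O(\varepsilon^{r+1})\big)\|z\|_{1/2}^2-O(1)\,\|z\|_{1/2}\big(\|z\|_0+\|f\|_{1/2}\big)\\
&\ge\tfrac\nu2\|z\|_{1/2}^2-O(\nu^{-1}\varepsilon^{-20}\mu^2).
\end{aligned}
$$

Since $\mathcal A\le2\|z\|_{1/2}^2$ and $\nu^{-2}\lesssim\varepsilon^{-8}$, the second inequality follows. ∎

## 6. Proof of Theorem 1

We return to the original parameters $(\gamma,h)$. Let $\sigma$ be given by Lemma 2, and put $s_0=2\sigma+1$. The integer $N$ will be large, depending only on $\sigma,s,s',S,M$. The modes are chosen after $N$, and then $\varepsilon$ is taken small. The exponents in (5.4) do not depend on $N$. Steps 1–3 use the rescaled variables, in which the depth is $nh$.

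**Step 1: the initial datum.** Put $\mu=\varepsilon^N$, $\lambda=\lceil\varepsilon^{-31}\rceil$, and

$$z_0=\tfrac\mu2\,e^{\mathrm i\lambda x}\big(1+e^{\mathrm i(\kappa x+\vartheta_0)}\big),\qquad u(0)=u_a(0)+\mathcal T(a)^{-1}z_0 .$$

Then $\|z_0\|_0\le\mu$. By Lemma 9,

$$\mathcal A(0)=\big(\tfrac14+o(1)\big)\lambda\mu^2\ge(\varepsilon^{-30}+1)\mu^2.\tag{6.1}$$

Let $u$ be the solution given by Lemma 2(b) with index $S+2$, transported by (2.7). Put $v=u-u_a$ and $z=\mathcal T(a(t))v$. By (5.1), $\|v(0)\|_{S+2}\lesssim\mu\lambda^{S+3}$. So for large $N$,

$$\|v(0)\|_{S+2}<\varepsilon\mu^{1/2},\qquad \|u(0)\|_{X^S}\lesssim\varepsilon.\tag{6.2}$$

**Step 2: the solution separates from $u_a$.** Put $T_1=8\nu^{-1}|\log\mu|$. Then $T_1\lesssim\varepsilon^{-r}|\log\varepsilon|$, and so $T_1\le\varepsilon^{-r-1/2}$.

Let $T_*\le T_1$ be the largest time such that $\|v\|_\sigma\le\varepsilon\mu^{1/2}$ on $[0,T_*]$. On this interval $\|u\|_\sigma\lesssim\varepsilon$, so the solution exists up to and beyond $T_*$.

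The function $v_t-d\mathcal X(u_a)v$ is the sum of three terms:

- the error caused by finite depth, which is $O(\varepsilon^{N+1})$ in $H^{\sigma-1}$ by Lemma 3;
- the residual $-\mathcal R(a(t))$, which is $O(\varepsilon^{N+1})$;
- the Taylor remainder of $\mathcal X$, which is $O(\|v\|_\sigma^2)=O(\varepsilon^2\mu)$ in $H^{\sigma-1}$ by (D1).

Hence $z$ satisfies the hypotheses of Proposition 11 on $[0,T_*]$. By (5.1), (5.4) and (6.1),

$$\|v(t)\|_{-1/4}\lesssim\varepsilon^{-10}\mu,\qquad 2\|z(t)\|_{1/2}^2\ge\mathcal A(t)\ge\mu^2e^{\nu t/4}.\tag{6.3}$$

If $T_*=T_1$, then $2\|z(T_1)\|_{1/2}^2\ge1$. This contradicts $\|z\|_{1/2}\lesssim\|v\|_\sigma\le\varepsilon$. Therefore $T_*<T_1$, and

$$\|v(T_*)\|_\sigma=\varepsilon\mu^{1/2}.$$

**Step 3: a high norm is large.** Let $\theta=(\sigma+\frac14)/(s+\frac14)$. Since $s\ge2\sigma+1$, we have $\theta<\frac12$. The interpolation inequality $\|v\|_\sigma\le\|v\|_{-1/4}^{1-\theta}\|v\|_s^\theta$ and (6.3) give

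$$\|v(T_*)\|_s^\theta\ge\varepsilon^{11}\mu^{\theta-1/2}.$$

For large $N$, it follows that $\|v(T_*)\|_s\ge\varepsilon^{-M-2}$.

**Step 4: the weaker norm stays small.** Now return to the original variables by (2.7). Norms change by fixed powers of $n$, and times are divided by $\sqrt n$.

Put $R=\varepsilon^{-M-1}$. We have $\|u\|_s\le CE_s$. So by (6.2) and Step 3, there is a first time $T_2<T_*/\sqrt n$ at which $E_s=R$.

On $[0,T_2]$, compare $(\eta,\psi,V,B)$ with the image under (2.7) of the corresponding deep water quadruple of $u_a$. The latter is $O(\varepsilon)$ in every fixed Sobolev norm. The difference is $O(\mu^{1/2})$ in $X^0$, by (D1) and Lemma 3, and it is $O(R)$ in $X^s$. By interpolation it is $O(\mu^{(1-s'/s)/2}R)$ in $X^{s'}$. For large $N$ this is $O(\varepsilon)$. Thus

$$\|u(0)\|_{X^S}+\sup_{[0,T_2]}\|u\|_{X^{s'}}\le Cn^C\varepsilon.\tag{6.4}$$

**Step 5: all three components are large.** We use equipartition of energy, in place of the second-order virial argument of [LMMT].

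By (2.6) and (6.4), we have $T_2>1$, and $c_0R\le E_s\le R$ on $[T_2-1,T_2]$, with $c_0>0$ independent of $\varepsilon$. On this interval $E_0\lesssim\varepsilon$, so $E_{s-1/2}=o(R)$ by interpolation. Put

$$\mathcal J=\big\langle|D|^{s+1/2}\eta,\ |D|^{s+1/2}w\big\rangle .$$

Then $|\mathcal J|\le E_sE_{s-1/2}=o(R^2)$. By (2.4) and symbolic calculus,

$$\Big|\mathcal J'-\|w\|_{s+1}^2+\|\eta\|_{s+1/2}^2\Big|\le C\big(\|u\|_\sigma E_s^2+E_sE_{s-1/2}\big)=o(R^2).$$

The mean value theorem gives a time $T\in[T_2-1,T_2]$ at which

$$\|w\|_{s+1}^2-\|\eta\|_{s+1/2}^2=o(R^2).$$

The sum of these two squares is at least $c_0^2R^2$. Hence both $\|\eta(T)\|_{s+1/2}$ and $\|w(T)\|_{s+1}$ are at least $c_0R/2$.

Now use (2.5), where $G(0)=|D|\tanh(h|D|)$ if $h<\infty$ and $G(0)=|D|$ if $h=\infty$. It shows that $\|V(T)\|_s$ and $\|B(T)\|_s$ are also at least a fixed multiple of $R$. For small $\varepsilon$, all three norms in Theorem 1 exceed $\varepsilon^{-M}$.

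**Step 6: choice of $\varepsilon$.** If $h=\infty$, then $n$ is fixed, and we take $\varepsilon=\delta/C_1$. If $h<\infty$, we take $\varepsilon=\delta|\log\delta|^{-C_1}$. For a large constant $C_1$, the right side of (6.4) is at most $\delta$, and $\varepsilon^{-M}\ge\delta^{-M}$. Finally,

$$T\le T_1\le Cn^C\varepsilon^{-r}|\log\varepsilon|,$$

which gives the stated bounds on $T$. ∎
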